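\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathtools,enumitem,a4wide}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\theoremstyle{definition}
\newtheorem{defin}[theorem]{Definition}
\def\eps{\varepsilon}
\def\R{\mathbb R}
\def\Z{\mathbb Z}
\def\F{\mathcal F}
\def\A{\mathcal A}
\def\HH{\mathcal H^2}
\def\sg{\mathfrak s}
\def\one{\mathbf 1}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\res}{\mathbin{\llcorner}}
\newcommand{\step}[1]{\medskip\noindent\emph{#1}}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Curl}{Curl}
\allowdisplaybreaks

\title[Polycrystalline limit]{Polycrystalline limit of particle interaction energies in three dimensions}
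\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study $n$ particles in $\R^3$ interacting through a radial kernel with a narrow well, for instance any sufficiently stiff Morse or power-law kernel. After subtraction of the bulk term, the energies $\Gamma$-converge to an interfacial energy for polycrystals, whose density is bounded above and below by the Read--Shockley expression $\theta|\log\theta|$ at small misorientation $\theta$. It follows that the ground state energy is $e_*n+f_*n^{2/3}+o(n^{2/3})$ with $f_*>0$, and that rescaled minimizers subconverge, with no loss of mass, to solutions of an isoperimetric problem. No reference lattice is assumed, and elastic deformations and defects of every kind are allowed.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

The object of this paper is the interaction energy
\[
E(X)=\sum_{1\le i\ne j\le n} g(|x_i-x_j|)
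\]
of a configuration $X$ of $n$ points in $\R^3$, together with its infimum $m_n$. For general locally integrable kernels, Carazzato, Pratelli and Topaloglu~\cite{CPT} show that $n^{-2}E$ $\Gamma$-converges to the corresponding energy on probability measures, and they deduce the convergence of minimizers when some measure has negative energy. In that case $m_n$ is of order $-n^2$, and the particles accumulate in a region of bounded size. The kernels that describe solids behave differently. The standard examples are the Morse and power-law (Lennard-Jones type) kernels
\begin{equation}\label{eq:examples}
g(r)=\frac{b\,e^{-a(r-1)}-a\,e^{-b(r-1)}}{a-b}\,,\qquad g(r)=\frac{b\,r^{-a}-a\,r^{-b}}{a-b}\,,\qquad a>b\,,
\end{equation}
with $b$ large. For them $m_n$ is of order $-n$, and the mean-field limit says nothing about ground states.

One then expects a body of size $n^{1/3}$, made of one or more crystalline grains, whose shape is governed by a correction of order $n^{2/3}$ to the energy. This leads to three questions. Do the rescaled minimizers converge to a macroscopic object? Does $m_n$ have a two-term expansion? Which continuum functional replaces the mean-field energy? See Blanc and Lewin~\cite{BL} for the background. Ca\~nizo and Ramos-Lora~\cite[Section~3]{CR} state the first question as problem (MO), and report that no result is known in three dimensions, even for sticky spheres.

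The bulk term was identified by Theil~\cite{T} for narrow wells in the plane, and by Flatley and Theil~\cite{FT} in space after adding a three-body potential. At the surface scale, Au Yeung, Friesecke and Schmidt~\cite{AFS} obtain macroscopic clusters in the plane, and the Wulff shape for sticky disks. Polycrystalline limits are derived in~\cite{DNP,FKS} for sticky disks, and by Kreutz and Ziereis~\cite{KZ} for more general rigid interactions. Cicalese, Kreutz and Leonardi~\cite{CKL} treat particles confined to a given three-dimensional lattice. In the models of~\cite{DNP,FKS,KZ,CKL} a crystal cannot deform elastically. With a smooth kernel it can, and dislocations allow its orientation to turn gradually, so even the formation of sharp grain boundaries has to be proved. Read and Shockley~\cite{RS} predicted that a boundary of small angle $\theta$ costs $\theta|\log\theta|$ per unit area. This law, and the formation of grains, were established in two-dimensional continuum models of dislocations by Lauteri and Luckhaus~\cite{LL} and by Fortuna, Garroni and Spadaro~\cite{FGS}. In higher dimensions, rigidity estimates for incompatible fields~\cite{CG} control the rotation linearly by the amount of dislocations, which does not exclude a gradual rotation.

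We answer the three questions for kernels with a narrow well. Set $\sg\coloneqq g(\sqrt{8/3})-3g(\sqrt3)$. For a small parameter $\alpha>0$ we assume:
\begin{enumerate}[label=(G\arabic*)]\addtolength{\itemsep}{4pt}
\item\label{G1} $g\colon[0,\infty)\to\R\cup\{+\infty\}$ is lower semicontinuous, $C^2$ on $(0,\infty)$, and negative for large $r$; moreover $\min g=g(1)=-1$, and $g\ge1/\alpha$ on $[0,1-\alpha]$;
\item\label{G2} if $r,r_0\in[\frac9{10},\frac{11}{10}]$, $g(r_0)\le-\frac12$ and $|g'(r_0)|\le1$, then
\[
g(r)\ge g(r_0)+g'(r_0)(r-r_0)+(r-r_0)^2\,;
\]
\item\label{G3} $\sg\ne0$ and $|g'|^2\le\alpha|\sg|$ on $[\frac75,\infty)$; moreover $|g|+|g'|+|g''|$ is at most $\alpha$ for $r\ge1+\alpha$, and at most $\alpha|\sg|r^{-20}$ for $r\ge\frac95$.
\end{enumerate}
There is an absolute constant $\alpha_0>0$ such that the following statements hold for $\alpha\le\alpha_0$. In particular, they hold for both kernels in~\eqref{eq:examples} whenever $a>b\ge b_0$, with $b_0$ absolute (Lemma~\ref{lem:examples}). Here $e_*$ is the energy per particle of a slightly relaxed close packing, which is hexagonal (hcp) if $\sg<0$, as in~\eqref{eq:examples}, and face-centered cubic (fcc) if $\sg>0$.

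\begin{itemize}
\item If $E(X_n)\le e_*n+Cn^{2/3}$, then the rescaled fields of local crystal orientations are precompact. Every limit $u$ is a $BV$ function that varies only by jumps (Theorem~\ref{thm:rigidity} and Proposition~\ref{prop:compact}).
\item At the surface scale, $E(X)-e_*\#X$ $\Gamma$-converges to
\[
\F(u)=\int_{J_u}\Phi(u^+,u^-,\nu_u)\,d\HH\,,
\]
which accounts for both free surfaces and grain boundaries. The density $\Phi$ is continuous, and it is comparable to $\theta|\log\theta|$ for small misorientations $\theta$, uniformly in the rotation axis and in the normal (Theorem~\ref{thm:gamma}).
\item $m_n=e_*n+f_*n^{2/3}+o(n^{2/3})$, where $f_*>0$ is the minimum of $\F$ at unit mass. Up to translations and subsequences, minimizers converge to a minimizer of $\F$, and their rescaled empirical measures converge to the uniform probability measure on a set of finite perimeter (Theorem~\ref{thm:min}).
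\end{itemize}

The main new tool is the rigidity theorem of Section~\ref{sec:rigidity}. We show that positional order holds on all dyadic cubes outside a family whose \emph{side lengths}, summed over all scales, are bounded by the energy. A boundary of angle $\theta$ contributes to this sum once for each scale between $1$ and $1/\theta$, and this produces the logarithm. To our knowledge, the Read--Shockley lower bound had not been obtained before, either in three dimensions or from a pair potential. The bulk estimate on which the argument rests follows the scheme of~\cite{T,FT}, with Hales' twelve-neighbor theorem~\cite{H} in place of the three-body term. We need it in a localized, two-sided form, and we prove it in full. What remains open is described in Remark~\ref{rem:open}.

Section~\ref{sec:prelim} contains the geometric facts that we use, and Section~\ref{sec:local} the bulk estimate. Section~\ref{sec:rigidity} treats rigidity and compactness. The $\Gamma$-limit and the behavior of minimizers are obtained in Section~\ref{sec:convergence}.

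\section{Preliminaries}\label{sec:prelim}

We always assume \ref{G1}--\ref{G3} with $\alpha$ small, and we put $\tau\coloneqq\sqrt{\alpha|\sg|}\le2\alpha$. In this section and the next, $c$ and $C$ are positive absolute constants, $c_g$ and $C_g$ may depend on $g$, and $\alpha_0$ is chosen last. Balls $B_r(x)$ are open.

A \emph{close packing} is a stack of triangular lattices of side $1$, in parallel planes at distance $\sqrt{2/3}$, each lying over holes of the previous one. It is the vertex set of a face-to-face tiling of $\R^3$ by regular tetrahedra and octahedra, called \emph{cells}. Every point of a cell is within $1/\sqrt2$ of one of its vertices. Within distance $1.9$ of a point of the packing there are
\begin{equation}\label{eq:shells}
12,\quad 6,\quad k,\quad 24-3k\quad\text{other points, at distances}\quad 1,\quad\sqrt2,\quad\sqrt{8/3},\quad\sqrt3\,.
\end{equation}
Here $k\in\{0,1,2\}$ counts the layers two steps away that are vertically aligned with the layer of the point. The hcp packing has $k\equiv2$, and the fcc packing has $k\equiv0$. The first part of the next theorem is due to Sch\"utte and van der Waerden~\cite{SW}. The second is due to Hales~\cite{H}, whose proof is computer-assisted; see also~\cite{BS}.

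\begin{theorem}[Twelve neighbors]\label{thm:hales}
Let $V\subset\R^3$ be nonempty, with mutual distances at least $1$. Each point of $V$ is at distance $1$ from at most twelve others. If this number is twelve for every point, then $V$ is a close packing.
\end{theorem}

Let $\Lambda^0\ni0$ be hcp and $k_*=2$ if $\sg<0$, and let $\Lambda^0\ni0$ be fcc and $k_*=0$ if $\sg>0$. The symmetry group $\Gamma^0$ of $\Lambda^0$ is transitive on points. On edges it has one orbit for fcc and two for hcp, and we call these orbits \emph{types}. For $\ell=(\ell_i)$ with $|\ell_i-1|\le10^{-3}$, let $A_\ell$ be the linear map that gives length $\ell_i$ to the edges of type $i$. It is a dilation for fcc, and a combination of a horizontal and a vertical dilation for hcp, so it commutes with the linear parts of $\Gamma^0$. Let $\ell^*$ minimize
\[
e(\ell)\coloneqq\sum_{p\in\Lambda^0\setminus\{0\}}g(|A_\ell p|)\,.
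\]
The terms with $|p|>1$ have total gradient $O(\tau)$, while $g(r)\ge-1+(r-1)^2$ near $1$ by~\ref{G2}. Hence
\begin{equation}\label{eq:relaxed}
|\ell^*_i-1|\le C\tau\,,\qquad\nabla e(\ell^*)=0\,,\qquad|g'(\ell_i^*)|\le C\tau\,,\qquad g(\ell_i^*)\le-1+C\tau^2\,,
\end{equation}
and \ref{G2} applies with $r_0=\ell_i^*$. We define
\[
e_*\coloneqq e(\ell^*)\,,\qquad\Lambda\coloneqq A_{\ell^*}\Lambda^0\,,\qquad\Gamma\coloneqq A_{\ell^*}\Gamma^0A_{\ell^*}^{-1}\,.
\]
Then $\Gamma$ is a group of isometries preserving $\Lambda$. We denote by $\Gamma_0$ the stabilizer of $0$, by $G$ the finite group of linear parts of $\Gamma$, and by $\varrho_*$ the density of $\Lambda$. The \emph{star} consists of $0$ and its twelve neighbors in $\Lambda$.

Let $V\ni0$ be a close packing or $\Lambda$. We write $P_r(V)$ for the set of vertices of the cells that meet $B_r$, and $P_r=P_r(\Lambda)$. Its \emph{edges} are the edges of those cells. For an edge $e=\{p,p'\}$ and maps $\phi,v\colon P_r(V)\to\R^3$ set
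\[
\delta_e(\phi)\coloneqq|\phi(p)-\phi(p')|-|p-p'|\,,\qquad s_e(v)\coloneqq(v(p)-v(p'))\cdot\frac{p-p'}{|p-p'|}\,.
\]
The \emph{accuracy} of $\phi$ is the minimum of $\max|\phi-T|$ over the isometries $T$ of $\R^3$.

\begin{lemma}\label{lem:cells}
For $r\ge2$ and $v\colon P_r(V)\to\R^3$ there is an infinitesimal rigid motion $m$ with $\max|v-m|\le Cr^2\max_e|s_e(v)|$. There is $\delta_0>0$ such that, for $2\le r\le5$, a map $\phi$ with accuracy at most $\delta_0$ has accuracy at most $C\max_e|\delta_e(\phi)|$.
\end{lemma}
\begin{proof}
Let $s=\max|s_e(v)|$. Tetrahedra and convex octahedra are infinitesimally rigid, so on each cell $v$ is within $Cs$ of an infinitesimal rigid motion. The motions of two cells with a common face differ by at most $Crs$ on $P_r(V)$. A generic segment in $B_r$ joins any two of our cells by a chain of at most $Cr$ such steps, which proves the first claim. If $\phi$ has accuracy $\delta$, attained at $T$, apply this to $v=T^{-1}\phi-\mathrm{id}$. Since $s_e(v)=\delta_e(\phi)+O(\delta^2)$ and $\mathrm{id}+m$ is within $C\delta^2$ of an isometry, we get $\delta\le C\max|\delta_e(\phi)|+C\delta^2$.
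\end{proof}

By Theorem~\ref{thm:hales} and compactness there is $\eta\in(0,\frac1{100})$ such that, in a set with mutual distances at least $1-\eta$, each point has at most twelve others within distance $1+\eta$. We call these its \emph{neighbors}, and we call finite sets with this separation \emph{admissible}. We may assume $\delta_0\le\eta/2$. For $x$ in an admissible set $X$ let
\[
q_0(x)\coloneqq12-\#\{\text{neighbors of }x\}+\sum_{y\text{ neighbor of }x}(|x-y|-1)^2\,.
\]
We will often use the following observation. If $\phi\colon P_r(V)\to X$ is within $\frac1{10}$ of an isometry $T$, then $\phi$ is injective and its image contains $X\cap B_r(T0)$. Indeed, every point of that ball is within $0.82<1-\eta$ of the image.

\begin{lemma}\label{lem:barlow}
There is an absolute $R_0$ such that, with $\sigma(x)^2\coloneqq\sum_{|y-x|\le R_0}q_0(y)$, the following holds. For every $x\in X$ there are a close packing $V\ni0$ and a map $\phi\colon P_5(V)\to X$ with $\phi(0)=x$ and $|\phi(p)-x-p|\le C\sigma(x)$.
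\end{lemma}
\begin{proof}
Consider admissible sets containing $0$ for which $\sum_{|y|\le j}q_0(y)\le1/j$, with $j\to\infty$. Any local limit is a close packing, by Theorem~\ref{thm:hales}. So if $R_0$ is large and $\sigma(x)\le c$, a map $\phi$ exists with error $\delta_0$. It sends edges to pairs of neighbors, hence $|\delta_e(\phi)|\le\sigma(x)$. Lemma~\ref{lem:cells} gives the claim after a rotation of $V$. If $\sigma(x)>c$, take $\phi\equiv x$.
\end{proof}

Fix a small absolute constant $\kappa\le\delta_0/10$. For $r\ge2$, an \emph{$r$-chart} is a map $\phi\colon P_r\to X$ with accuracy at most $\kappa/r$, and $\phi(0)$ is its \emph{center}. Let $X_{[r]}$ be the set of centers of $r$-charts. The particles in $X_{[2]}$ are called \emph{crystalline}. For them, $d(x)$ is the least accuracy of a $2$-chart centered at $x$, and an isometry attaining it is called \emph{optimal at $x$}. For the other particles we set $d(x)\coloneqq1$.

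\begin{lemma}[Charts]\label{lem:charts}
Let $X$ be admissible and $r\ge2$.
\begin{enumerate}[label=\textup{(\alph*)}]
\item Suppose that two isometries $T,T'$ map the star to within $\delta\le\kappa$ of $X$, and map $0$ to within $\delta$ of the same particle. Then $|T\gamma-T'|\le2\delta$ on the star for some $\gamma\in\Gamma_0$.
\item Two $r$-charts that agree on a $\Gamma$-image of the star coincide. The $r$-charts with the same center as $\phi$ are the maps $\phi\circ\gamma$, $\gamma\in\Gamma_0$.
\item Let $\delta=\max\{d(y):|y-x|\le r+4\}$. If $r^3\delta\le c$, then $x$ is the center of an $r$-chart with accuracy at most $Cr^2\delta$.
\end{enumerate}
\end{lemma}
\begin{proof}
(a) Both isometries label the particle and all of its twelve neighbors by the star. The resulting permutation changes distances by at most $4\kappa$, so it preserves distances exactly on the star of $\Lambda^0$. An orthogonal map that preserves the star of fcc or hcp preserves the whole packing, so the permutation belongs to $\Gamma_0$.

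(b) The two isometries differ by at most $2\kappa/r$ on the image of the star, hence by at most $C\kappa$ on $P_r$. The separation of $X$ forces the charts to agree. The second claim follows from this and (a).

(c) Let $T_0$ be optimal at $x_0=x$. Given $p\in P_r$, choose an edge path $0=p_0,\dots,p_N=p$ in $P_r$ with $N\le Cr$, and $\gamma_j\in\Gamma$ with $\gamma_j0=p_j$ and $\gamma_0=\mathrm{id}$. Suppose that $T_j\gamma_j$ is optimal at $x_j$. Then $T_j\gamma_{j+1}$ maps the star to within $\delta$ of $X$, and maps $0$ near a particle $x_{j+1}$. If $d(x_{j+1})\le\delta$, part (a) gives $T_{j+1}$ such that $T_{j+1}\gamma_{j+1}$ is optimal at $x_{j+1}$ and $|T_{j+1}-T_j|\le Cr\delta$ on $P_r$. Inductively $|T_j-T_0|\le Cr^2\delta$ on $P_r$, so all the $x_j$ stay within $r+4$ of $x$ and the construction continues. Set $\phi(p)=x_N$.
\end{proof}

We write $E_x\coloneqq\sum_{y\ne x}g(|x-y|)$. The next lemma is standard; see~\cite[Section~1.2]{BL} and~\cite{T,FT}.

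\begin{lemma}\label{lem:exist}
For every $n$ the infimum $m_n$ is attained, and every minimizer is admissible.
\end{lemma}
\begin{proof}
Argue by induction on $n$. Two minimizers placed far apart attract each other, so $m_n<m_j+m_{n-j}$ for $0<j<n$. Minimizing sequences therefore have bounded diameter, and $m_n$ is attained. In a minimizer $E_x\le0$, since $x$ can be sent to infinity. Let $N$ be the largest number of particles in a closed ball of diameter $1-\alpha$, and let $x$ lie in such a ball. Each unit cube holds at most $CN$ particles, so $0\ge E_x\ge(N-1)/\alpha-CN$. Thus $N=1$.
\end{proof}

\begin{lemma}\label{lem:examples}
For every small $\alpha>0$ there is $b_0$ such that the kernels~\eqref{eq:examples} satisfy \textup{\ref{G1}--\ref{G3}}, with $\sg<0$, whenever $a>b\ge b_0$.
\end{lemma}
\begin{proof}
Write $g(r)=h(t)$, with $t=t(r)$ equal to $r-1$ or to $\log r$. If $I(t)=\int_0^te^{-(a-b)s}ds$, then
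\[
h=-(1+bI)e^{-bt}\,,\qquad h'=abIe^{-bt}\,,\qquad h''=abe^{-at}-bh'=-abh-(a+b)h'\,.
\]
So $g$ decreases up to $r=1$ and increases afterwards. For $t<0$ we have $I\le t$, and~\ref{G1} follows. For $bt\ge1$ we have $0<I\le t$, $aI\le1+bt$ and $ae^{-at}\le be^{-bt}$. Hence $h\le-e^{-bt}$ and $|h|+|h'|+|h''|\le Cb^2(1+bt)e^{-bt}$. In particular $\sg\le-\frac12e^{-bt(\sqrt{8/3})}$ for large $b$. Since $t(\sqrt{8/3})$ is smaller than both $2t(7/5)$ and $t(9/5)$, we obtain~\ref{G3}.

By the last formula for $h''$, for large $b$ we have $g''>2$ at each point of $[\frac9{10},\frac{11}{10}]$ where $g\le-\frac14$ and $|g'|\le2$. The parabola $P$ in~\ref{G2} satisfies $P<-\frac14$ and $|P'|\le2$ on this interval, and $r_0$ is a strict local minimum of $g-P$. If $g(r)<P(r)$, then $g-P$ has a local maximum between $r_0$ and $r$. There $|g'|\le2$ and $g\le\max\{g(r_0),g(r)\}<-\frac14$, so $(g-P)''>0$, a contradiction.
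\end{proof}

\section{Local Energy Estimates}\label{sec:local}

The excess $E_x-e_*$ has no sign, and it is of first order in the strain. We now show that the first-order terms cancel against slowly varying weights.

\begin{prop}\label{prop:local}
For every admissible $X$ and every Lipschitz function $\zeta\ge0$,
\[
c_g\sum_{X}\zeta d^2-C_g\Lip(\zeta)\sum_Xd\ \le\ \sum_{x\in X}\zeta(x)(E_x-e_*)\ \le\ C_g\sum_{X}\zeta d^2+C_g\Lip(\zeta)\sum_Xd\,.
\]
\end{prop}
\begin{proof}
Write $\av h=\sum_X\zeta h$. If $0\le h\le Cd$, then
\begin{equation}\label{eq:transfer}
\sum_x\zeta(x)\sum_{|y-x|\le r}h(y)\le Cr^3\av h+Cr^4\Lip(\zeta)\sum_Xd\qquad(r\ge1)\,.
\end{equation}
Below we omit the terms containing $\Lip(\zeta)\sum d$. They carry at most one more power of $r$ than the terms we keep, and they add up to at most $C_g\Lip(\zeta)\sum d$. Let $N_r$ be the indicator function of $X\setminus X_{[r]}$, let $N=N_2$, and put $W\coloneqq d^2(1-N)+|\sg|N$. By Lemma~\ref{lem:charts}(c), $N_r(x)\le Cr^6\sum_{|y-x|\le r+4}d(y)^2$. Therefore
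\begin{equation}\label{eq:Nr}
\av{N_r}\le Cr^9\av{d^2}\,,\qquad\text{and also}\qquad|\sg|\av{d^2}\le\av W\,.
\end{equation}
For crystalline $x$ with $2$-chart $\phi$ set $q(x)=\sum_{e\ni0}\delta_e(\phi)^2$, and set $q=q_0$ at the other particles. Then $q\le Cd^2$ and $q_0\le2q+C\tau^2$.

\step{Step 1. Linearization.} With a smooth partition of unity write $g=\sum_{j\ge0}g_j$. Here $g_0=g$ on $[0,\frac95]$ and $g_0=0$ beyond $1.85$. For $j\ge1$, $g_j$ is supported in $[\frac95,2^{j+1}]$ and $\|g_j\|_{C^2}\le C\tau^22^{-20j}$. Let $E^j_x$ and $e^j(\ell)$ be the corresponding parts of $E_x$ and $e(\ell)$, let $e^j_*=e^j(\ell^*)$, and put $r_0=2$ and $r_j=2^{j+2}$.

Fix $j$ and $r=r_j$. The functional
\[
v\longmapsto\sum_{p\in P_r\setminus\{0\}}g_j'(|p|)\,\frac p{|p|}\cdot(v(p)-v(0))
\]
vanishes on infinitesimal rigid motions. By Lemma~\ref{lem:cells} and the Hahn--Banach theorem it equals $\sum_e\lambda^j_es_e(v)$, where
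\[
\sum_e|\lambda_e^0|\le C\tau\,,\qquad\sum_e|\lambda^j_e|\le Cr_j^5\|g_j\|_{C^2}\quad(j\ge1)\,.
\]
Testing with $v=(\partial_iA_\ell)A_\ell^{-1}$ at $\ell^*$ shows that the $\lambda_e^j$ with $e$ of type $i$ add up to $\partial_ie^j(\ell^*)$. So, by~\eqref{eq:relaxed},
\begin{equation}\label{eq:nostress}
\sum_j\sum_{e\text{ of type }i}\lambda^j_e=0\qquad\text{for each }i\,.
\end{equation}
Let $Y^j_e(x)$ be the mean of $\delta_e(\phi)$ over the $4r_j$-charts centered at $x$, or zero if there are none. For $j\ge1$ we claim that
\begin{equation}\label{eq:far}
\Big|E^j_x-e^j_*-\sum_e\lambda^j_eY^j_e(x)\Big|\le Cr_j^{11}\|g_j\|_{C^2}\sum_{|y-x|\le4r_j+4}d(y)^2\,.
\end{equation}
If Lemma~\ref{lem:charts}(c) applies with radius $4r_j$, this is Taylor's formula. Otherwise the last sum is at least $cr_j^{-6}$, while the left side is at most $Cr_j^5\|g_j\|_{C^2}$. For $j=0$ and crystalline $x$, Taylor's formula gives
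\begin{equation}\label{eq:near}
E^0_x-e^0_*=\sum_e\lambda_e^0Y^0_e(x)+\tilde q(x)+O\big(\alpha d(x)^2+\tau d(x)N_8(x)\big)\,.
\end{equation}
Here $\tilde q$ is the sum of the Taylor remainders of $g$ on the twelve edges at $x$, so that $q\le\tilde q\le C_gq$ by~\ref{G2}.

\step{Step 2. Cancellation of the linear terms.} Fix an edge $e_i\ni0$ of each type. Let $Y_i(x)$ be the mean of $\delta_{e_i}$ over the $2$-charts centered at $x$, or zero if there are none. Let $e=\gamma e_i$ be an edge of $P_r$, with $r=r_j$ and $\gamma\in\Gamma$, so that $|\gamma0|\le2r$. The map $\phi\mapsto\phi\circ\gamma|_{P_2}$ sends $4r$-charts to $2$-charts, and it is injective by Lemma~\ref{lem:charts}(b). Its image contains every $2$-chart centered in $X_{[8r]}$: such a chart extends to an $8r$-chart $\phi'$, and $\phi'\circ\gamma^{-1}|_{P_{4r}}$ is a preimage. Each center carries $\#\Gamma_0$ charts, the map moves centers by at most $Cr$, and $|\delta_{e_i}|\le2d$ on $2$-charts. Hence
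\[
|\av{Y^j_e-Y_i}|\le2\av{d(1-N)N_{8r}}\,.
\]
Multiply by $|\lambda_e^j|$ and sum; the contribution of the $Y_i$ vanishes by~\eqref{eq:nostress}. By~\eqref{eq:transfer}, \eqref{eq:Nr} and~\eqref{eq:far}, the errors with $j\ge1$ total at most $C\sum_jr_j^{14}\|g_j\|_{C^2}\av{d^2}\le C\alpha\av W$. For $j=0$ use $\tau dN_{16}\le\sqrt\alpha\,(d^2+|\sg|N_{16})$ at crystalline particles, and~\eqref{eq:Nr}. We arrive at
\begin{equation}\label{eq:identity}
\av{E_x-e_*}=\av{\tilde q(1-N)}+\av{(E^0_x-e^0_*)N}+O\big(\sqrt\alpha\av W\big)\,.
\end{equation}
This proves the upper bound.

\step{Step 3. Defects.} Let $k(x)$ be the number of particles whose distance from $x$ lies in $(1.55,1.68)$, and let $Z$ be the indicator function of $\{k\ne k_*\}$. Note that $Z\le N$. Since $e(\ell^*)$ is at most the energy per particle of $\Lambda^0$, we have $e^0_*\le-12+6g(\sqrt2)+24g(\sqrt3)+k_*\sg+C\tau^2$.

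The neighbors of $x$ contribute at least $-12+q_0(x)$ to $E^0_x$. If $\sigma(x)\le c$, then Lemma~\ref{lem:barlow} and~\eqref{eq:shells} show that the other particles contribute $6g(\sqrt2)+24g(\sqrt3)+k(x)\sg+O(\tau\sigma(x))$, and that $(k(x)-k_*)\sg\ge|\sg|Z(x)$. If $\sigma(x)>c$, all these further terms are $O(\alpha)=O(\alpha\sigma(x)^2)$. In both cases
\[
E^0_x-e^0_*\ge q_0+|\sg|Z-C\sqrt\alpha\,(\sigma^2+|\sg|)\,.
\]
Moreover $\av{\sigma^2N}\le C\av q+C\tau^2\av N$ by~\eqref{eq:transfer}. So~\eqref{eq:identity} yields
\begin{equation}\label{eq:almost}
\av{E_x-e_*}\ge\tfrac12\av{q+|\sg|Z}-C\sqrt\alpha\av W\,.
\end{equation}

\step{Step 4. Coercivity.} Suppose that $\sigma(x)\le c$ and that $Z=0$ in $B_2(x)$. The close packing of Lemma~\ref{lem:barlow} then has $k=k_*$ on its layers $-1,0,1$, so its layers $-3,\dots,3$ are those of a copy of $\Lambda^0$. These contain the corresponding copy of $A_{\ell^*}^{-1}P_2$, and $x$ is crystalline because $C(\sigma(x)+\tau)\le\kappa/2$. Thus $\av N\le C\av{\sigma^2N}+C\av Z$. Absorbing the term $C\tau^2\av N$, we get $\av N\le C\av{q+Z}$.

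Next let $x$ be crystalline with $2$-chart $\phi$, let $e$ be an edge of $P_2$, and let $y$ be the image of one of its endpoints. If $x\in X_{[8]}$, recentering the chart at $y$ gives $\delta_e(\phi)^2\le q(y)$. In any case $\delta_e(\phi)^2\le2q_0(y)+C\tau^2$. By Lemma~\ref{lem:cells},
\[
d(x)^2\le C\sum_{|y-x|\le4}q(y)+C\tau^2N_8(x)\,.
\]
Together with~\eqref{eq:Nr}, the two estimates give $\av W\le C\av{q+|\sg|Z}+C\alpha\av W$. For small $\alpha$, \eqref{eq:almost} now implies $\av{E_x-e_*}\ge c\av W\ge c|\sg|\av{d^2}$.
\end{proof}

From now on all constants may depend on $g$. Put
\[
F(X)\coloneqq E(X)-e_*\#X\,,\qquad\Omega_X\coloneqq\bigcup_{x\in X}B_1(x)\,.
\]
The Voronoi cell of a crystalline particle $x$ lies in $B_{0.9}(x)$ and is determined by the $2$-chart at $x$, so its volume is $1/\varrho_*+O(d(x))$. In particular, the nearest particle to a point outside $\Omega_X$ is never crystalline, and $\partial\Omega_X$ is covered by the unit spheres around the other particles. The isoperimetric inequality and Proposition~\ref{prop:local} with $\zeta=1$ give
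\begin{equation}\label{eq:global}
c\,(\#X)^{2/3}\le\sum_Xd^2\,,\qquad c\sum_Xd^2\le F(X)\le C\sum_Xd^2\,.
\end{equation}

\section{Rigidity and Compactness}\label{sec:rigidity}

In the presence of dislocations or disclinations there is no global map from $X$ to $\Lambda$. We therefore work with the field of local crystals.

Let $DS\in O(3)$ denote the linear part of an isometry $S$. A \emph{frame} is a coset $L=\Gamma S$; it encodes the \emph{crystal} $S^{-1}\Lambda$. Its \emph{orientation} is $[L]=G\,DS$, a point of the compact manifold $M\coloneqq G\backslash O(3)$. Crystals with the same orientation are translates of each other. Let $\theta$ be the distance on $M$ induced by the Euclidean norm of matrices. We embed $M$ smoothly in the unit sphere of a Euclidean space, so that $\theta(\omega,\omega')$ is comparable to $|\omega-\omega'|$. For $r\ge1$ set
\[
\|S-S'\|_{x,r}\coloneqq|Sx-S'x|+r|DS-DS'|\,,\qquad\rho_{x,r}(\Gamma S,\Gamma S')\coloneqq\min_{\gamma\in\Gamma}\|S-\gamma S'\|_{x,r}\,.
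\]
The first distance is invariant under the left action of $\Gamma$, and $\rho_{x,1}\le C$. A nontrivial $\gamma\in\Gamma$ either has $D\gamma\ne I$ or is a lattice translation, so $\|\gamma S-S\|_{x,r}\ge2c_0$ for some $c_0>0$. Consequently
\begin{equation}\label{eq:lift}
\|S-S'\|_{x,r}<c_0\quad\Longrightarrow\quad\|S-S'\|_{x,r}=\rho_{x,r}(\Gamma S,\Gamma S')\,.
\end{equation}
We also assume that distinct elements of $G$ are at distance at least $10c_0$.

\begin{defin}
A \emph{frame field} is a measurable map $L$ from $\R^3$ to frames, together with a bounded measurable function $w\ge0$ such that $\rho_{x,1}(L(x),L(y))\le w(z)$ whenever $x,y\in B_3(z)$. A frame $\Gamma S$ is a \emph{$b$-fit} on a ball $B$ if, for all $x$ in a subset of $B$ of measure at least $\frac{99}{100}|B|$, some $S_x\in L(x)$ satisfies $|S_xx-Sx|\le b$ and $|DS_x-DS|\le c_0$.
\end{defin}

\begin{lemma}\label{lem:fits}
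Let $L_1$ be a $b$-fit on $B=B_r(z)$, and let $L_2$ be a $b$-fit on a ball $B'$ of radius at most $r$ with $|B\cap B'|\ge|B|/8$. If $b\le c$, then $\rho_{z,r}(L_1,L_2)\le Cb$.
\end{lemma}
\begin{proof}
Write $L_i=\Gamma S_i$. For $x$ in a set $U\subset B$ with $|U|\ge|B|/10$ there is $\gamma_x\in\Gamma$ such that $|S_1x-\gamma_xS_2x|\le2b$ and $|DS_1-D\gamma_xDS_2|\le2c_0$. Thus $D\gamma_x$ does not depend on $x$. Choose $S_2$ so that $\gamma_{x_0}=\mathrm{id}$ for one $x_0\in U$. Then on $U$ the affine map $f=S_1-S_2$ is within $2b$ of the translation lattice of $\Gamma$. Let $\xi$ be the operator norm of $Df$, and suppose that $\xi>0$. A chord of $B$ in a direction of maximal stretching is mapped near at most $C(1+r\xi)$ lattice points, and each of them accounts for a length at most $4b/\xi$. Hence $|U|\le Cr^2b(1+r\xi)/\xi$, which gives $r\xi\le Cb$ for small $b$. Since $|f(x_0)|\le2b$, the claim follows.
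\end{proof}

In the rest of this section the scales $r,s,t$ belong to $\{1,2,4,\dots\}$. A dyadic cube $Q$ has side $t_Q\ge1$ and center $x_Q$. Given a small constant $\delta_*$, we call $Q$ \emph{strained} if $\int_{B_{4t_Q}(x_Q)}w>\delta_*t_Q^2$. We call a pair $(z,r)$ \emph{good} if
\begin{equation}\label{eq:good}
\sum\big\{t_Q^{3/2}:\ Q\text{ strained},\ t_Q\le r,\ |x_Q-z|\le2r\big\}<r^{3/2}\,,
\end{equation}
and \emph{bad} otherwise. The exponent $3/2$ is below $2$, so most segments avoid the bad region, and it is above $1$, so bad cubes can be counted. If $(z,r)$ is good, then the cube of side $r$ containing $z$ is not strained, and therefore
\[
a(z,r)\coloneqq\frac1{r^2}\int_{B_{2r}(z)}w\le\delta_*\,.
\]

The next proposition is the heart of the paper. Induction on the scale rules out holonomy, and integration along segments then restores the constant that the induction has lost. The use of random segments and of a tetrahedron is borrowed from Korn inequalities for functions with a small jump set~\cite{CCF}.

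\begin{prop}[Positional order]\label{prop:order}
There is $C_0$ such that, if $\delta_*$ is small enough, every frame field has a $C_0a(z,r)$-fit on $B_r(z)$ whenever $(z,r)$ is good. For $r=1$ one can take $L(z)$.
\end{prop}
\begin{proof}
We choose a large power of two $K$, then $C_0$, and then $\delta_*$. The constants $C$ depend on none of these, and $C_K$ depends on $K$ but not on $C_0$ or $\delta_*$. Let $B=B_r(z)$ and $a=a(z,r)$.

For $x,y\in B$ with $|x-y|\le1$ we have $\rho_{x,1}(L(x),L(y))\le\int_{B_1(x)}w\le r^2a$. If $r\le K$, a chain of at most $K$ steps shows that $L(z)$ is a $CK^4a$-fit. Now let $r>K$, put $s=r/K$, and assume the claim at all smaller scales.

\step{Step 1. Choice of segments.} Consider the balls $\overline B_{2t}(x)$ with $x\in B$, $t\le s$ and $(x,t)$ bad. They lie in $B_{2r}(z)$, so by~\eqref{eq:good} any disjoint subfamily satisfies $\sum t_i^{3/2}\le r^{3/2}$. By Vitali's lemma their centers are covered by a finite union $U$ of balls of radii $11t_i$, with $\sum t_i^2\le K^{-1/2}r^2$.

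For $x\in B\setminus U$ all the pairs $(x,t)$ with $t\le s$ are good. Put $\beta(x)=\sum_{t\le s}a(x,t)/t$ there, and $\beta=0$ on $U$. By the Cauchy--Schwarz inequality, $\beta^2\le C\delta_*\sum_{t\le s}t^{-3/2}a(\cdot,t)$. Since $\int_Ba(x,t)\,dx\le Ctr^2a$, we obtain
\[
\int_B(w+\beta^2/\delta_*)\le Cr^2a\,.
\]
For $x,y\in B$ let $x_i=x+\frac i{2r}(y-x)$, $0\le i\le2r$, and $H(x,y)=\sum_i(w+\beta^2/\delta_*)(x_i)$. Call the pair $(x,y)$ \emph{clear} if $[x,y]\cap U=\emptyset$ and $H(x,y)\le Ka$.

Let $x,y$ be independent and uniform in $B$. Each fixed convex combination of them has density at most $8/|B|$. So $H$ has mean at most $Ca$, and $[x,y]$ meets a given ball of radius $t$ with probability at most $Ct^2/r^2$. A pair is therefore clear with probability at least $1-CK^{-1/2}$. Choose $y_1,\dots,y_4$ at random within $r/100$ of the vertices of a regular tetrahedron with center $z$ and edge $r$. If $K$ is large, there is a choice for which the six pairs $(y_i,y_j)$ are clear and the set
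\[
Y=\{y\in B:\ (y_j,y)\text{ is clear for }j=1,\dots,4\}
\]
has measure at least $\frac{99}{100}|B|$. This fixes $K$.

\step{Step 2. Lifting along a segment.} For $x\in B\setminus U$ and $t\le s$ let $L_{x,t}$ be the fit given by induction, with $L_{x,1}=L(x)$. By Lemma~\ref{lem:fits}, for $x,x'\in B\setminus U$ with $|x-x'|\le t$,
\begin{equation}\label{eq:ladder}
\begin{aligned}
\rho_{x,t}(L_{x,t},L_{x,t/2})&\le CC_0\,a(x,t)\qquad(t\ge2)\,,\\
\rho_{x,t}(L_{x,t},L_{x',t})&\le CC_0\,\big(a(x,t)+a(x',t)\big)\,.
\end{aligned}
\end{equation}
Both bounds are at most $CC_0\delta_*$, which we take much smaller than $c_0$. Passing successively to nearest representatives, any element of $L(x)$ determines elements of $L_{x,2},\dots,L_{x,s}$. We call the last one its \emph{top}. This construction commutes with the action of $\Gamma$.

Let $(x,y)$ be clear and $S_0\in L(x)$. Let $S_i\in L(x_i)$ be nearest to $S_{i-1}$, and let $S_{i,t}\in L_{x_i,t}$ be determined by $S_i$ as above. We claim that
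\[
\|S_{i,t}-S_{j,t}\|_{x_i,t}=\rho_{x_i,t}(L_{x_i,t},L_{x_j,t})\qquad\text{if }i\le j\le i+t\,.
\]
For $j=i+1$ use induction on $t$. Passing through the level $t/2$ and using~\eqref{eq:ladder} bounds the left side by $CC_0\delta_*$, so~\eqref{eq:lift} applies. For general $j$ use induction on $j$ in the same way. At the level $s$ the segment is covered in $2K$ jumps, and $a(x_i,s)\le K^2a$. Thus
\begin{equation}\label{eq:tops}
\|S_{i,s}-S_{0,s}\|_{z,r}\le C_KC_0\,a\,,\qquad|DS_i-DS_{i,s}|\le CC_0\,\beta(x_i)\,.
\end{equation}

\step{Step 3. Recovery of the constant.} Fix $S_{y_1}\in L(y_1)$, with top $S$. For $y\in Y\cup\{y_2,y_3,y_4\}$ let $S_y\in L(y)$ be obtained by lifting along $[y_1,y]$, and put
\[
v(y)\coloneqq S^{-1}S_yy-y\,,
\]
also for $y=y_1$. Consider one of our clear pairs $(x,y)$ with $x=y_j$, and lift along it starting from $S_x$. By~\eqref{eq:tops}, the final representative and $S_y$ have tops within $C_KC_0\delta_*$ of $S$. By~\eqref{eq:lift} these tops coincide, so the lift ends at $S_y$.

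Let $O_i=DS^{-1}DS_i$ along this segment. By~\eqref{eq:tops}, for small $\delta_*$,
\[
\sum_i|O_i-I|^2\le CC_0^2\delta_*Ka+C_KC_0^2a^2/r\le a\,.
\]
Since $\|S_{i+1}-S_i\|_{x_i,1}\le w(x_i)$, summation along the segment gives
\[
v(y)-v(x)=\sum_{i<2r}(O_i-I)(x_{i+1}-x_i)+O(Ka)\,.
\]
For an orthogonal matrix $O$ and a vector $\xi$ one has $\xi\cdot(O-I)\xi=-\frac12|(O-I)\xi|^2$. Hence
\begin{equation}\label{eq:korn}
|(v(y)-v(x))\cdot(y-x)|\le CKar\,,\qquad|v(y)-v(x)|\le CK\sqrt{ar}\,.
\end{equation}
Apply~\eqref{eq:korn} to the edges of the tetrahedron. We get $m(y)=m_0+W(y-z)$, with $W$ skew, such that $|v(y_j)-m(y_j)|\le CKa$ and $|W|\le CK\sqrt{a/r}$. For $y\in Y$, \eqref{eq:korn} then gives $|(v-m)(y)\cdot(y-y_j)|\le CKar$ for all $j$. Taking differences in $j$ shows that $|(v-m)(y)|\le CKa$.

Define $S'y=S(z+m_0+e^W(y-z))$. On $Y$ we have $|S_yy-S'y|\le CKa+Cr|W|^2\le CK^2a$, and $|DS_y-DS'|\le CK\sqrt{\delta_*}\le c_0$. So $\Gamma S'$ is a $CK^2a$-fit. This constant does not involve $C_0$, and the induction closes with $C_0=CK^4$.
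\end{proof}

We use the notation of~\cite{AFP} for $BV$ functions, and we say that $u$ is a \emph{pure jump} function if $Du$ is concentrated on $J_u$. Let
\[
\psi(\theta)\coloneqq\theta\log(6/\theta)\,,\qquad\psi(0)\coloneqq0\,,
\]
which is concave and increasing on $[0,2]$.

\begin{theorem}[Rigidity]\label{thm:rigidity}
Let $\eps_k\to0$, and let $(L_k,w_k)$ be frame fields such that the measures $\eps_k^{-1}w_k(x/\eps_k)^2dx$ converge locally weakly-$*$ to a Radon measure $\mu$. Then a subsequence of $u_k(x)=[L_k(x/\eps_k)]$ converges in $L^1_{\rm loc}$ to a pure jump function $u\in BV_{\rm loc}(\R^3;M)$, and
\[
\psi(|u^+-u^-|)\,\HH\res J_u\le C\mu\,.
\]
\end{theorem}
\begin{proof}
We drop the index $k$. Let $R$ be a power of two comparable to $\eps^{-3/4}$, and consider only dyadic cubes of side at most $R$. Call $Q$ \emph{bad} if $(x_Q,t_Q)$ is bad or $t_Q=R$, and \emph{good} otherwise. For good $Q$ let $L_Q$ be the fit of Proposition~\ref{prop:order}, let $\omega_Q=[L_Q]$, and let $a_Q=a(x_Q,t_Q)$. Suppose that $Q'$ is also good, and that it is either a child of $Q$ or a cube of the same size sharing a face with $Q$. By Lemma~\ref{lem:fits}, and fixing $\delta_*$ small enough,
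\begin{equation}\label{eq:adjacent}
t_Q\,\theta(\omega_Q,\omega_{Q'})\le\rho_{x_Q,t_Q}(L_Q,L_{Q'})\le CC_0(a_Q+a_{Q'})\le\tfrac1{100}\min\{1,c_0\}\,.
\end{equation}

\step{Step 1. Counting bad cubes.} Let $\mathcal Mw$ be the maximal function of $w$ over radii up to $10R$; we use it as in~\cite{N}. On a strained cube $Q$ we have $\mathcal Mw\ge c/t_Q$. Hence
\[
\sum_{Q\text{ strained}}t_Q=\int\sum_{\substack{Q\ni x\\ \text{strained}}}t_Q^{-2}\,dx\le C\int(\mathcal Mw)^2\le C\int w^2\,.
\]
If $(x_Q,t_Q)$ is bad, then $t_Q\le t_Q^{-1/2}\sum t_{Q'}^{3/2}$, with the sum as in~\eqref{eq:good}. A given $Q'$ occurs for a bounded number of cubes $Q$ of each side $t\ge t_{Q'}$. So the sides of these bad cubes also add up to at most $C\int w^2$.

For the cubes that meet a given set, these estimates involve only the $CR$-neighborhood of that set, and $\eps R\to0$. In a region of diameter $O(1/\eps)$ the cubes of side $R$ contribute $O(\eps^{-3}R^{-2})=o(\eps^{-2})$. Therefore
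\begin{equation}\label{eq:count}
\text{every weak-$*$ limit of}\quad\eps^2\sum_{Q\text{ bad}}t_Q\,\delta_{\eps x_Q}\quad\text{is at most }C\mu\,,
\end{equation}
and these measures are locally bounded.

\step{Step 2. The $BV$ bound.} Fix $t$ independently of $k$. For a good cube $Q$ of side $t$, let $Q^*\supset Q$ be the largest dyadic cube such that all the dyadic cubes between $Q$ and $Q^*$ are good. The parent of $Q^*$ is bad. Set $u^t=\omega_{Q^*}$ on $Q$, and give $u^t$ a fixed value in $M$ on the bad cubes of side $t$.

If $x\in Q$ lies in no bad cube of side at most $t$, then~\eqref{eq:adjacent} shows that $\omega_Q$ and $\omega_{Q^*}$ are within $C\log R\;\mathcal Mw(x)$ of $[L(x)]$. After rescaling, this bound is $O(\eps^{1/2}|\log\eps|)$ in $L^2_{\rm loc}$. By~\eqref{eq:count}, the excluded set has locally a rescaled volume $O(\eps t^2)$. So the rescalings of both $Q\mapsto\omega_Q$ and $u^t$ differ from $u_k$ by $o(1)$ in $L^1_{\rm loc}$.

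Let $Q_1,Q_2$ be good cubes of side $t$ with a common face and with $Q_1^*\ne Q_2^*$. Assume that the side $s$ of $Q_1^*$ is at most that of $Q_2^*$. The cube of side $s$ containing $Q_2$ is good. It differs from $Q_1^*$, since the parent of $Q_1^*$ is bad. Summing~\eqref{eq:adjacent} over the scales from $s$ upwards, we find that
\begin{equation}\label{eq:jump}
\text{the common face lies in }\partial Q_1^*\,,\qquad\theta(\omega_{Q_1^*},\omega_{Q_2^*})\le\frac1{50s}\,.
\end{equation}
Take $t=1$. Each child, of side $s$, of a bad cube contributes at most $Cs^2/s$ to $|Du^1|$, and each bad unit cube contributes at most $C$. By~\eqref{eq:count}, a subsequence of $u_k$ converges to some $u\in BV_{\rm loc}(\R^3;M)$ with $|Du|\le C\mu$.

\step{Step 3. One curl estimate for each scale.} Fix $\omega_0\in M$ and a representative $O_0\in O(3)$. There is $t_0$, independent of $\omega_0$, such that the ball of radius $4/t_0$ about $\omega_0$ has an isometric lift $\omega\mapsto\hat\omega$ to a neighborhood of $O_0$. Let $\chi$ be a smooth cutoff, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. For $t\ge t_0$ define the smooth matrix-valued function
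\[
h_t(\omega)\coloneqq\chi\big(t\,\theta(\omega,\omega_0)\big)\,(\hat\omega-O_0)\,.
\]
We claim that, with the curl taken row by row,
\begin{equation}\label{eq:curl}
\sum_{t\ge t_0}|\Curl h_t(u)|\le C\mu\,.
\end{equation}

For a cube $Q$ of side $t$, put $\chi_Q=\chi(t\,\theta(\omega_{Q^*},\omega_0))$ if $Q$ and the $26$ cubes around it are good, and $\chi_Q=0$ otherwise. If $\chi_Q\ne0$, all these cubes have orientations within $3/t$ of $\omega_0$. Let $\mathbf e_j$ be the coordinate vectors. For two such cubes $Q$ and $Q'=Q+t\mathbf e_j$, take $S\in L_Q$ with $DS=\hat\omega_Q$, take the nearest $S'\in L_{Q'}$, and set
\[
\xi_j(Q)\coloneqq\frac{S'x_{Q'}-Sx_Q}t-O_0\mathbf e_j=(\hat\omega_Q-O_0)\mathbf e_j+O\Big(\frac{a_Q+a_{Q'}}t\Big)\,.
\]
This is well defined because $S$ is unique up to a lattice translation, and $|\xi_j|\le C/t$. By~\eqref{eq:lift} and~\eqref{eq:adjacent}, the two ways around a square of four such cubes lead to the same representative. Hence
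\[
\xi_i(Q)+\xi_j(Q+t\mathbf e_i)=\xi_j(Q)+\xi_i(Q+t\mathbf e_j)\,.
\]
Let $\Xi_j=\chi_Q\xi_j(Q)$ on $Q$. By Step 2, the rescaling of $\Xi_j$ tends to $h_t(u)\mathbf e_j$ in $L^1_{\rm loc}$. If $\partial_i^t$ denotes the difference quotient with step $t$, the last identity gives
\[
\int_Q|\partial_i^t\Xi_j-\partial_j^t\Xi_i|\le Ct\,\big(|\chi_{Q+t\mathbf e_i}-\chi_Q|+|\chi_{Q+t\mathbf e_j}-\chi_Q|\big)\,.
\]

We sum $t|\chi_{Q_1}-\chi_{Q_2}|$ over the faces of the grid. The faces within distance $3t$ of a bad cube of side $t$ contribute at most $Ct$ for each such cube. Any other face with a nonzero contribution is as in~\eqref{eq:jump}, so $|\chi_{Q_1}-\chi_{Q_2}|\le Ct/s$. Since $\partial Q_1^*$ contains $6s^2/t^2$ faces, the cube $Q_1^*$ is charged at most $Cs$. Moreover, it is charged only if
\[
\frac1{2t}\le\theta(\omega_{Q_1^*},\omega_0)\le\frac3t\,,
\]
and this happens for at most three values of $t$. So, \emph{even after summing over $t$}, each bad cube together with its children is charged at most $C$ times its side. Applying lower semicontinuity to finitely many values of $t$ at a time, we obtain~\eqref{eq:curl} from~\eqref{eq:count}.

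\step{Step 4. Conclusion.} Let $\widetilde Du$ be the diffuse part of $Du$, and let $\tilde u$ be the approximate limit of $u$. Consider the set where $\theta(\tilde u,\omega_0)<1/t$. By the chain rule~\cite[Theorem~3.96]{AFP}, the diffuse part of $D_jh_t(u)$ there equals $OW_j|\widetilde Du|$, with $O$ orthogonal, $W_j$ skew, and $\sum_j|W_j|\ge c$. The linear map $(W_j)\mapsto(W_i\mathbf e_j-W_j\mathbf e_i)$ is injective on triples of skew matrices, because a three-index tensor that is skew in one pair of indices and symmetric in another vanishes. Hence $|\Curl h_t(u)|\ge c|\widetilde Du|$ on this set.

On the part of $J_u$ where both traces are within $1/t$ of $\omega_0$, the density of $|\Curl h_t(u)|$ is comparable to the norm of $\hat u^+-\hat u^-$ restricted to $\nu_u^\perp$. The difference of two nearby orthogonal matrices has two equal singular values and a third one equal to zero. So this norm is at least $c|u^+-u^-|$.

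Write $u^\pm=\tilde u$ outside $J_u$, and let $n(x,\omega_0)$ be the number of $t\ge t_0$ such that both $u^\pm(x)$ are within $1/t$ of $\omega_0$. We have shown that $n(\cdot,\omega_0)|Du|\le C\mu$. The same bound then holds for the supremum of $n(\cdot,\omega_0)$ over a countable dense set of $\omega_0$. Outside $J_u$ this supremum is infinite, so $\widetilde Du=0$. On $J_u$ it is at least $\log_2(1/|u^+-u^-|)-C$. Together with $|Du|\le C\mu$, this proves the theorem.
\end{proof}

We return to particles. Let $M_0\coloneqq M\cup\{0\}$, where $0$ stands for vacuum. The \emph{orientation field} $u_X\colon\R^3\to M_0$ equals $[\Gamma T^{-1}]$ on the Voronoi cell of a crystalline particle with optimal isometry $T$, and it is $0$ elsewhere. A different choice of $T$ changes it by $O(d)$, which affects no limit below. Let $\A$ be the class of pure jump functions $u\in BV(\R^3;M_0)$ with $\int_{J_u}\psi(|u^+-u^-|)\,d\HH<\infty$. Note that $|u|$ is the indicator function of the occupied region $\{u\ne0\}$.

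Given $\eps_k\to0$, a sequence of admissible sets $X_k$ is \emph{bounded} if $\sup\eps_k^2F(X_k)<\infty$. We associate with it
\[
u_k\coloneqq u_{X_k}(\cdot/\eps_k)\,,\qquad\mu_k\coloneqq\eps_k^2\sum_{x\in X_k}d(x)^2\delta_{\eps_kx}\,,\qquad\lambda_k\coloneqq\eps_k^2\sum_{x\in X_k}(E_x-e_*)\delta_{\eps_kx}\,.
\]

\begin{prop}[Compactness]\label{prop:compact}
Every bounded sequence has a subsequence along which $u_k\to u\in\A$ in $L^1_{\rm loc}$, and
\[
\mu_k\to\mu\,,\qquad\lambda_k\to\lambda\,,\qquad\eps_k^3\sum_{x\in X_k}\delta_{\eps_kx}\to\varrho_*|u|\,dx
\]
against compactly supported Lipschitz functions. The limits $\mu$ and $\lambda$ are finite measures, and
\begin{equation}\label{eq:limits}
c\mu\le\lambda\le C\mu\,,\qquad\psi(|u^+-u^-|)\,\HH\res J_u\le C\lambda\,,\qquad\lambda(\R^3)\le\liminf\eps_k^2F(X_k)\,.
\end{equation}
\end{prop}
\begin{proof}
By~\eqref{eq:global}, $\mu_k(\R^3)$ and $\eps_k^3\#X_k$ are bounded, so $\eps_k^3\sum d=O(\eps_k^{1/2})$. Proposition~\ref{prop:local} now gives $c\mu_k(\zeta)-o(1)\le\lambda_k(\zeta)\le C\mu_k(\zeta)+o(1)$ for each Lipschitz $\zeta\ge0$. This yields $\mu$, $\lambda$ and the first part of~\eqref{eq:limits}. Using $1-\zeta$, with $\zeta$ a cutoff function, yields the last part. The volume of the Voronoi cells shows that the empirical measures are asymptotic to $\varrho_*|u_k|\,dx$, and that
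\begin{equation}\label{eq:mass}
\eps_k^3\#X_k=\varrho_*\int|u_k|+o(1)\,.
\end{equation}

To build a frame field from $X=X_k$, fill the vacuum by setting $\widehat X=X\cup(\Lambda\setminus\Omega_X)$. This set is $(1-\eta)$-separated and comes within distance $2$ of every point. Lemma~\ref{lem:charts}, being local, applies to it; let $\hat d$ be its function $d$. On $X$ we have $\hat d\le d$. An added point either has $\hat d=0$, or is within distance $10$ of a particle of $X$ that is not crystalline.

Let $L(x)=\Gamma T^{-1}$ if the point of $\widehat X$ nearest to $x$ is crystalline with optimal isometry $T$, and $L(x)=\Gamma$ otherwise. By Lemma~\ref{lem:charts}(a),(c) and the bound $\rho_{x,1}\le C$, this is a frame field with
\[
w(z)^2=C\sum_{y\in X,\ |y-z|\le C}d(y)^2\,.
\]
Theorem~\ref{thm:rigidity} provides a limit $\bar u$ of its orientations. The sets $\eps_k\Omega_{X_k}$ subconverge locally to a set $\Omega$ with $|D\one_\Omega|\le C\mu$. Finally, $u_X=\one_{\Omega_X}[L]$ except within distance $C$ of the particles that are not crystalline. Hence $u_k\to u=\one_\Omega\bar u$, and $u$ has the required properties.
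\end{proof}

\section{Convergence of Energies and Minimizers}\label{sec:convergence}

A pair $(u,\lambda)$ that arises as in Proposition~\ref{prop:compact}, for some sequence $\eps_k\to0$, is called a \emph{limit pair}. Limit pairs are preserved by rigid motions, and by dilations under which $\lambda$ scales like an area. By~\ref{G3}, the particles at distance more than $r$ from $x$ contribute $O(r^{-17})$ to $E_x$. So two bounded sequences whose rescalings agree in an open set have the same $\lambda$ there.

In this section $Q$ denotes an open unit cube centered at $0$, with two faces orthogonal to $\nu\in S^2$. For $\omega^\pm\in M_0$ let $u_0$ be equal to $\omega^\pm$ on $\{\pm x\cdot\nu>0\}$. We define
\[
\Phi(\omega^+,\omega^-,\nu)\coloneqq\inf\big\{\lambda(Q):\ Q\text{ as above},\ (u,\lambda)\text{ a limit pair},\ u=u_0\text{ in }Q\big\}\,.
\]
We set $\F(u)\coloneqq\int_{J_u}\Phi(u^+,u^-,\nu_u)\,d\HH$ for $u\in\A$, and $\F(u)\coloneqq+\infty$ otherwise.

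The empty set counts as the crystal of orientation $0$. Given crystals $\Lambda^\pm$ of orientations $\omega^\pm$, let
\[
N(\Lambda^+,\Lambda^-)\coloneqq\{x\in\Lambda^+:x\cdot\nu>1\}\cup\{x\in\Lambda^-:x\cdot\nu<-1\}\,.
\]
Restricting this set to $Q/\eps_k$ shows that $\Phi\le C$, and a perfect crystal shows that $\Phi(\omega,\omega,\nu)=0$. Also $\Phi(\omega^+,\omega^-,\nu)=\Phi(\omega^-,\omega^+,-\nu)$.

\begin{lemma}\label{lem:closure}
If $(u^j,\lambda^j)$ are limit pairs and $u^j\to u_0$ in $L^1(Q)$, then
\[
\Phi(\omega^+,\omega^-,\nu)\le\liminf_j\lambda^j(\overline Q)\,.
\]
\end{lemma}
\begin{proof}
We may assume that $\lambda^j(\overline Q)$ has a finite limit. Fix nonnegative Lipschitz functions $\zeta_i\nearrow\one_Q$ with compact support in $Q$. From the $j$-th sequence select a term with $\eps<1/j$, for which the orientation field in $L^1(Q)$ and the values $\lambda_k(\zeta_i)$, $i\le j$, are within $1/j$ of their limits, and for which $\mu_k(\overline Q)\le C\lambda^j(\overline Q)+1$. Delete the particles outside $Q/\eps$. This adds at most $C\eps^{-2}$ to the sum of $d^2$ in the cube, so the new sequence is bounded. Any of its limit pairs has $u=u_0$ in $Q$ and $\lambda(\zeta_i)\le\lim\lambda^j(\overline Q)$ for all $i$.
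\end{proof}

The upper bound in the next lemma comes from three arrays of dislocations. We place them by averaging a projection onto the circle, in the spirit of~\cite{HKL}.

\begin{lemma}[Read--Shockley law]\label{lem:RS}
For all $\omega^\pm\in M_0$ and $\nu\in S^2$,
\[
c\,\psi(|\omega^+-\omega^-|)\le\Phi(\omega^+,\omega^-,\nu)\le C\,\psi(|\omega^+-\omega^-|)\,.
\]
\end{lemma}
\begin{proof}
The lower bound follows from~\eqref{eq:limits}. Since $\Phi\le C$, for the upper bound we may assume that $\omega^\pm\in M$ have representatives $O^\pm$ with $\theta=|O^+-O^-|>0$ small. Let $b_1,b_2,b_3$ be a basis of the translation lattice of $\Gamma$, and write $(O^+-O^-)x=\sum_j(\xi_j\cdot x)b_j$, with $|\xi_j|\le C\theta$. Let $s(x)$ be $\theta\,x\cdot\nu$ truncated to $[0,1]$. For $\varphi\in[0,1]^3$ put
\[
z_j(x)=1-s(x)+s(x)e^{2\pi i(\xi_j\cdot x+\varphi_j)}\,,\qquad y(x)=O^-x+\sum_j\frac{\arg z_j(x)}{2\pi}\,b_j\,.
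\]
Where $z\coloneqq\min_j|z_j|$ is positive, $y$ is defined modulo the lattice and $|\nabla y-O^-|\le C\theta/z$. On the two sides of the slab $\{0<s<1\}$, the map $y$ is an isometry with linear part $O^\pm$. Let
\[
X=\{x\in Q/\eps:\ z(x)>C_1\theta,\ y(x)\in\Lambda\}\,,
\]
with $C_1$ large and $\theta<1/(2C_1)$. Since $z$ is $C\theta$-Lipschitz, on the ball of radius $10$ about any $x\in X$ there is a branch of $y$ that is bi-Lipschitz with constant $1+O(\theta/z(x))$. So $X$ is admissible. At distance more than $10$ from $\partial Q/\eps$ we have $d\le C\min\{1,\theta/z\}$, and there $d=0$ at distance more than $10$ from the slab.

Now $|z_j|\ge c\,\big(|s-\frac12|+\dist(\xi_j\cdot x+\varphi_j,\frac12+\Z)\big)$. The mean of $\min\{1,\theta/z\}^2$ over $\varphi$ is therefore at most $C\theta^2/(\theta+|s-\frac12|)$, and the integral of this across the slab is at most $C\theta|\log\theta|$. The function $\min\{1,\theta/z\}$ varies by a bounded factor on unit balls, so sums over $X$ are controlled by integrals. Choosing $\varphi$ suitably for each $\eps$, we obtain a limit pair with $u=u_0$ in $Q$ and $\lambda(Q)\le C\mu(Q)\le C\theta|\log\theta|$.
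\end{proof}

The definition of $\Phi$ prescribes neither the sequence of scales nor the translations of the two crystals. The next lemma shows that any translations can be imposed at negligible cost, by an elastic deformation. This will allow us to repeat one competitor at all larger scales.

\begin{lemma}\label{lem:patch}
Let $\omega^\pm$, $\nu$ and $0<\delta<\frac1{10}$ be given. There are a cube $Q$, a Lipschitz function $\zeta$ with $\one_{(1-2\delta)Q}\le\zeta\le\one_{(1-\delta)Q}$, and arbitrarily large numbers $T$ with the following property. For all crystals $\Lambda^\pm$ of orientations $\omega^\pm$ there is an admissible $Y\subset TQ$ that agrees with $N(\Lambda^+,\Lambda^-)$ in $TQ\setminus(1-3\delta)TQ$ and satisfies
\[
\sum_{x\in Y}\zeta(x/T)(E_x-e_*)\le\big(\Phi(\omega^+,\omega^-,\nu)+C\delta\big)T^2\,.
\]
\end{lemma}
\begin{proof}
Take a bounded sequence $X_k$ whose limit has $u=u_0$ in $Q$ and $\lambda(Q)\le\Phi+\delta$, and put $T_k=1/\eps_k$. Let $\Lambda_k^\pm$ be arbitrary crystals of orientations $\omega^\pm$. It suffices to construct a bounded sequence $Y_k\subset T_kQ$ with the required boundary values, all of whose limit pairs satisfy $\lambda'(Q)\le\Phi+C\delta$. Since the $\Lambda_k^\pm$ are arbitrary, the conclusion then holds with $T=T_k$ for all large $k$, uniformly in the crystals.

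Fix a large $h\ge1/\delta$. Choose a nondegenerate closed interval $I\subset(1-5\delta,1-4\delta)$ such that $\bigcup_{s\in I}\partial(sQ)$ has $\mu$-measure at most $\delta$. By averaging, there are $s_k\in I$ such that, on the $10h^2$-neighborhood of the boundary of $Q_k=s_kT_kQ$,
\[
\sum d^2+\int|u_{X_k}-u_0|=o(T_k^2)\,.
\]
Consequently we can cover $\partial Q_k$, up to an area $o(T_k^2)$, by disjoint squares of side $h^2$ with two properties. The center $z$ of each square is at distance more than $10h^2$ from the edges of $Q_k$ and from $\nu^\perp$. On $B_{10h^2}(z)$ the quantity above is $o(1)$, uniformly over the squares.

Consider such a square, say in $\{x\cdot\nu>0\}$. If $\omega^+=0$, then $X_k\cap B_{3h^2}(z)$ is empty, and we attach the empty set to the square. Otherwise Lemma~\ref{lem:charts}(c) shows that in $B_{3h^2}(z)$ the set $X_k$ consists of the points $x_p=p+v+o(1)$, $p\in\Lambda_k^+$, for some $v$ with $|v|\le C$. Let $t(p)$ be the signed height of $p$ above the square, positive outside $Q_k$. We attach to the square the points
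\[
x_p\quad\text{if }t(p)\le0\,,\qquad p+\big(1-t(p)/h\big)_+v\quad\text{if }t(p)>0\,.
\]
They agree with $X_k$ below height $-C$, and with $\Lambda_k^+$ above height $h+C$.

Let $V_k$ be the $2h$-neighborhood of $\partial Q_k$. Define $Y_k$ to be $X_k$ in $Q_k\setminus V_k$, and $N(\Lambda_k^+,\Lambda_k^-)$ in $T_kQ\setminus(Q_k\cup V_k)$. In $V_k$ keep only the attached points that project into their square at distance at least $1$ from its sides. For large $h$ and $k$ the set $Y_k$ is admissible.

There are at most $ChT_k^2$ particles within distance $4$ of $V_k$. Those that project into a square at distance more than $10$ from its sides have $d\le C/h+o(1)$. The others number at most $Ch\cdot h^2\cdot T_k^2/h^4+o(T_k^2)$. Together they contribute at most $(C/h+o(1))T_k^2$ to $\sum d^2$, so $Y_k$ is bounded. Along a subsequence with $s_k\to s$, its limit measures satisfy $\lambda'=\lambda$ in $sQ$, and
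\[
\lambda'(Q\setminus sQ)\le C\mu'(Q\setminus sQ)\le C\big(\mu(\partial(sQ))+1/h+\delta\big)\le C\delta\,.\qedhere
\]
\end{proof}

Call $u\in\A$ \emph{polyhedral} if it has bounded support, takes finitely many values, and its jump set is, up to a null set, a finite union of polygons.

\begin{lemma}\label{lem:poly}
Let $u$ be polyhedral, let $\delta>0$, and let $\eps_k\to0$ be arbitrary. There is a bounded sequence $X_k$, with $\eps_kX_k$ contained in a fixed ball, such that $u_k\to u$ in $L^1$ and every limit measure satisfies $\lambda\le(\Phi(u^+,u^-,\nu_u)+C\delta)\,\HH\res J_u$.
\end{lemma}
\begin{proof}
Subdivide $J_u$ into polygons that meet only along their boundaries and on which the traces are constant. Choose a crystal for each value of $u$, and fill the corresponding region, dilated by $1/\eps_k$, with it. Remove the points within distance $1$ of $J_u/\eps_k$.

For each polygon take $Q$, $\zeta$ and a large $T$ from Lemma~\ref{lem:patch}. Tile the dilated polygon by translates of $TQ$ centered on it, leaving out a strip along its boundary. The width of the strip can be chosen independently of $k$ so that all the cubes are disjoint and each is at distance more than $1$ from the other polygons. Replace the content of each cube by the corresponding set $Y$. The result $X_k$ is admissible, and $d=0$ outside a neighborhood of $J_u/\eps_k$ of fixed width. So the sequence is bounded, $u_k\to u$, and the $\lambda_k$ have bounded total variation.

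Let $\zeta_j$ be the translate of $\zeta(\cdot/T)$ that belongs to the $j$-th cube. The particles outside this cube change $\sum\zeta_j(E_x-e_*)$ by at most $CT^3(\delta T)^{-17}$, so this sum is at most $(\Phi+C\delta)T^2$. A particle $x$ with $\sum_j\zeta_j(x)<1$ is at distance at least $\delta T/2$ from each modified region, that is, from each translate of $(1-3\delta)TQ$. For such $x$ we have $|E_x-e_*|\le C(1+D)^{-17}$, where $D$ is the distance from $x$ to the union of $J_u/\eps_k$ and the modified regions. For large $T$ these particles contribute at most $C\delta T^2$ per cube, plus $O(1/\eps_k)$ from the strips. The rescaled cubes have diameter tending to zero, and the bound on $\lambda$ follows.
\end{proof}

\begin{theorem}[$\Gamma$-convergence]\label{thm:gamma}
Suppose that $g$ satisfies \textup{\ref{G1}--\ref{G3}} with $\alpha\le\alpha_0$. Then $\Phi$ is continuous and comparable to $\psi(|\omega^+-\omega^-|)$. For every sequence $\eps_k\to0$ the following holds.
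\begin{enumerate}
\item If the $X_k$ are admissible and $u_k\to u$ in $L^1_{\rm loc}$, then
\[
\F(u)\le\liminf_k\eps_k^2\big(E(X_k)-e_*\#X_k\big)\,.
\]
\item For every $u\in\A$ there are admissible $X_k$ such that $u_k\to u$ in $L^1$, $\eps_k^3\#X_k\to\varrho_*\int|u|$, and
\[
\F(u)=\lim_k\eps_k^2\big(E(X_k)-e_*\#X_k\big)\,.
\]
\end{enumerate}
\end{theorem}
\begin{proof}
\emph{Step 1. Continuity.} In $2Q$, insert a thin layer with value $\omega$ between the two phases of $u_0$, and extend by zero. Apply Lemma~\ref{lem:poly}, let the thickness and $\delta$ tend to zero, and use Lemma~\ref{lem:closure}. This gives
\[
\Phi(\omega^+,\omega^-,\nu)\le\Phi(\omega^+,\omega,\nu)+\Phi(\omega,\omega^-,\nu)\,.
\]
By Lemma~\ref{lem:RS}, $\Phi$ is continuous in $\omega^\pm$, uniformly in $\nu$. It is invariant under a simultaneous rotation of its three arguments, hence jointly continuous.

\step{Step 2. The liminf inequality.} We use the blow-up method of~\cite{FM}. If the lower limit is finite, a subsequence realizing it has a limit pair $(u,\lambda)$, and $u\in\A$. Up to a null set, $J_u$ is a countable disjoint union of compact subsets of $C^1$ surfaces. Differentiate $\lambda$ with respect to the area measure of each of them. For $\HH$-a.e.\ $x\in J_u$, and $Q$ a cube with two faces orthogonal to $\nu_u(x)$, the density equals $\lim_{r\to0}r^{-2}\lambda(x+r\overline Q)$. The blow-ups of $(u,\lambda)$ at $x$ are limit pairs, so by Lemma~\ref{lem:closure} this density is at least $\Phi(u^+(x),u^-(x),\nu_u(x))$. Thus $\F(u)\le\lambda(\R^3)$, and~\eqref{eq:limits} gives (1).

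\step{Step 3. Recovery sequences.} By Lemma~\ref{lem:poly}, \eqref{eq:mass} and a diagonal argument, it is enough to approximate $u$ in $L^1$ by polyhedral functions whose energies have upper limit at most $\F(u)$.

We first reduce to finitely many values. In the Euclidean space containing $M_0$, take a cubic grid of small mesh $h$, translated uniformly at random. Let $\Pi_h$ send each grid cell that meets $M_0$ to a point of $M_0$ in that cell, chosen measurably. Then $\Pi_h0=0$, and $\Pi_hu\to u$ in $L^1$ uniformly in the translation. Since $Du$ is concentrated on $J_u$, the coarea formula shows that almost every superlevel set of each coordinate of $u$ has finite perimeter, with reduced boundary contained in $J_u$ up to a null set. So almost surely $\Pi_hu\in\A$ and
\[
\F(\Pi_hu)=\int_{J_u}\Phi(\Pi_hu^+,\Pi_hu^-,\nu_u)\,d\HH\,.
\]
Let $\theta=|u^+-u^-|$. If $\theta\ge h$, the integrand is at most $C\psi(\theta)$. If $\theta<h$, it is nonzero with probability at most $C\theta/h$, so its mean is at most $C\theta\psi(h)/h\le C\psi(\theta)$. By Step 1 and dominated convergence, the mean of $\F(\Pi_hu)$ tends to $\F(u)$.

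Now let $u$ take finitely many values. By a theorem of Braides, Conti and Garroni~\cite{BCG}, on any bounded cube $u$ is an $L^1$ limit of functions with values in the same finite set and with polyhedral jump sets, along which interfacial energies with continuous densities converge. Apply this on $(-D-1,D+1)^3$, and set the approximating functions equal to zero outside $(-D',D')^3$. For a suitable $D'\in(D,D+1)$, the energy added by the cut is at most $C$ times their $L^1$ norm outside $(-D,D)^3$. Since $u\in L^1$, letting $D\to\infty$ completes the proof.
\end{proof}

It remains to show that ground states lose no mass. As in~\cite{CPT}, we exclude vanishing and dichotomy; here the second is ruled out by the strict concavity of $m\mapsto m^{2/3}$. Define
\[
f_*\coloneqq\inf\Big\{\F(u):\ u\in\A,\ \varrho_*\int|u|=1\Big\}\,.
\]

\begin{theorem}[Ground states]\label{thm:min}
Suppose that $g$ satisfies \textup{\ref{G1}--\ref{G3}} with $\alpha\le\alpha_0$. Then $f_*$ is positive and attained, and
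\[
m_n=e_*n+f_*n^{2/3}+o(n^{2/3})\qquad\text{as }n\to\infty\,.
\]
Let $X_n$ be admissible $n$-point configurations with $E(X_n)=m_n+o(n^{2/3})$, for instance minimizers. Every subsequence has a further subsequence along which, after translations, $u_{X_n}(n^{1/3}\,\cdot)$ converges in $L^1(\R^3)$ to a minimizer $u$ for $f_*$, and
\[
\frac1n\sum_{x\in X_n}\delta_{n^{-1/3}x}\longrightarrow\varrho_*\one_{\{u\ne0\}}\,dx
\]
narrowly. The set $\{u\ne0\}$ has finite perimeter and volume $1/\varrho_*$.
\end{theorem}
\begin{proof}
The sequence $f(n)\coloneqq m_n-e_*n$ is subadditive. By Lemma~\ref{lem:exist} and~\eqref{eq:global}, using the $n$ points of $\Lambda$ nearest to $0$ as a competitor, we have $cn^{2/3}\le f(n)\le Cn^{2/3}$.

Given $u\in\A$ of unit mass and $\delta\in(0,1)$, take a recovery sequence for $\eps_n=((1-\delta)n)^{-1/3}$. It has $(1-\delta+o(1))n$ particles, and subadditivity gives $\limsup n^{-2/3}f(n)\le\F(u)+C\delta^{2/3}$. Hence
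\[
0<f_-\coloneqq\liminf n^{-2/3}f(n)\le\limsup n^{-2/3}f(n)\le f_*\,.
\]
Let $X_k$ be any admissible sequence with $n_k=\#X_k\to\infty$ and $\eps_k^2F(X_k)\to f_-$, where $\eps_k=n_k^{-1/3}$. We show that $f_-=f_*$ and that $X_k$ has the stated compactness property. This proves all the assertions.

\step{Excluding vanishing.} The sets $\Omega_k=\eps_k\Omega_{X_k}$ have volume between two positive constants, and bounded perimeter. The Sobolev inequality on the cubes $Q_j$ of the unit grid gives $\sum_j|\Omega_k\cap Q_j|^{2/3}\le C$, so $\max_j|\Omega_k\cap Q_j|\ge c$. After translations, Proposition~\ref{prop:compact} therefore provides a limit $u$ whose mass $m=\varrho_*\int|u|$ lies in $(0,1]$.

\step{Excluding dichotomy.} Let $D_k\to\infty$ so slowly that the balls of radii $D_k/\eps_k$ and $(D_k+2)/\eps_k$ both contain $(m+o(1))n_k$ particles. Average
\[
\sum_{|x|<r\le|y|}|g(|x-y|)|
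\]
over $r\in(D_k/\eps_k,(D_k+1)/\eps_k)$. A pair is counted with probability at most $\eps_k|x-y|$. If it is counted and $|x-y|\le1/\eps_k$, then $y$ is one of the $o(n_k)$ particles between the two spheres. The longer pairs contribute $O(n_k\eps_k^{17})$. So the average is $o(\eps_k^{-2})$.

For some $r$, the inner and outer parts $X_k'$ and $X_k''$ thus satisfy $F(X_k)=F(X_k')+F(X_k'')+o(\eps_k^{-2})$. The orientation fields of $X_k'$ converge locally to $u$, and $X_k''$ has $(1-m+o(1))n_k$ particles. By Theorem~\ref{thm:gamma} and scaling,
\[
f_-\ge\F(u)+f_-(1-m)^{2/3}\ge f_*m^{2/3}+f_-(1-m)^{2/3}\,.
\]
Since $f_*\ge f_->0$ and $m>0$, this forces $m=1$ and $\F(u)=f_*=f_-$. No mass is lost, so the local convergences of Proposition~\ref{prop:compact} improve to narrow convergence and, by~\eqref{eq:mass}, to convergence in $L^1(\R^3)$.
\end{proof}

\begin{remark}\label{rem:open}
The constants $\alpha_0$ and $b_0$ come from compactness arguments and are not explicit. In particular, nothing is claimed for the classical exponents $(a,b)=(12,6)$. However, Sections~\ref{sec:rigidity} and~\ref{sec:convergence} use the narrowness of the well only through the results of Sections~\ref{sec:prelim} and~\ref{sec:local}.

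The density $\Phi$ is given by a cell formula and is not computed. We do not decide whether the minimizers of $\F$ are single crystals, in which case they fill the Wulff shape of $\Phi(\omega,0,\cdot)$, or whether several grains can do better. For the same reason we obtain convergence of minimizers only along subsequences.
\end{remark}

\begin{thebibliography}{99}\small

\bibitem{AFP} L. Ambrosio, N. Fusco, D. Pallara, \emph{Functions of bounded variation and free discontinuity problems}, Oxford University Press, 2000.

\bibitem{AFS} Y. Au Yeung, G. Friesecke, B. Schmidt, \emph{Minimizing atomic configurations of short range pair potentials in two dimensions: crystallization in the Wulff shape}, Calc. Var. Partial Differential Equations 44 (2012).

\bibitem{BL} X. Blanc, M. Lewin, \emph{The crystallization conjecture: a review}, EMS Surv. Math. Sci. 2 (2015), 255--306.

\bibitem{BS} K. B\"or\"oczky, L. Szab\'o, \emph{12-neighbour packings of unit balls in $\mathbb E^3$}, Acta Math. Hungar. 146 (2015).

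\bibitem{BCG} A. Braides, S. Conti, A. Garroni, \emph{Density of polyhedral partitions}, Calc. Var. Partial Differential Equations 56 (2017).

\bibitem{CR} J. A. Ca\~nizo, A. Ramos-Lora, \emph{Discrete minimizers of the interaction energy in collective behavior: a brief numerical and analytic review}, arXiv:2403.00594.

\bibitem{CPT} D. Carazzato, A. Pratelli, I. Topaloglu, \emph{Particle approximation of nonlocal interaction energies}, Nonlinear Anal., doi:10.1016/j.na.2025.113974.

\bibitem{CCF} A. Chambolle, S. Conti, G. Francfort, \emph{Korn--Poincar\'e inequalities for functions with a small jump set}, Indiana Univ. Math. J. 65 (2016).

\bibitem{CKL} M. Cicalese, L. Kreutz, G. P. Leonardi, \emph{Emergence of Wulff-crystals from atomistic systems on the FCC and HCP lattices}, Comm. Math. Phys. 402 (2023).

\bibitem{CG} S. Conti, A. Garroni, \emph{Sharp rigidity estimates for incompatible fields as a consequence of the Bourgain Brezis div-curl result}, C. R. Math. Acad. Sci. Paris 359 (2021).

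\bibitem{DNP} L. De Luca, M. Novaga, M. Ponsiglione, \emph{$\Gamma$-convergence of the Heitmann--Radin sticky disc energy to the crystalline perimeter}, J. Nonlinear Sci. 29 (2019).

\bibitem{FT} L. Flatley, F. Theil, \emph{Face-centered cubic crystallization of atomistic configurations}, Arch. Ration. Mech. Anal. 218 (2015).

\bibitem{FM} I. Fonseca, S. M\"uller, \emph{Quasi-convex integrands and lower semicontinuity in $L^1$}, SIAM J. Math. Anal. 23 (1992).

\bibitem{FGS} M. Fortuna, A. Garroni, E. Spadaro, \emph{On the Read--Shockley energy for grain boundaries in 2D polycrystals}, Comm. Pure Appl. Math. 78 (2025).

\bibitem{FKS} M. Friedrich, L. Kreutz, B. Schmidt, \emph{Emergence of rigid polycrystals from atomistic systems with Heitmann--Radin sticky disk energy}, Arch. Ration. Mech. Anal. 240 (2021).

\bibitem{H} T. C. Hales, \emph{A proof of Fejes T\'oth's conjecture on sphere packings with kissing number twelve}, arXiv:1209.6043.

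\bibitem{HKL} R. Hardt, D. Kinderlehrer, F.-H. Lin, \emph{Stable defects of minimizers of constrained variational principles}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 5 (1988).

\bibitem{KZ} L. Kreutz, T. Ziereis, \emph{Emergence of rigid polycrystals from atomistic systems with general interactions}, arXiv:2604.19239.

\bibitem{LL} G. Lauteri, S. Luckhaus, \emph{An energy estimate for dislocation configurations and the emergence of Cosserat-type structures in metal plasticity}, arXiv:1608.06155.

\bibitem{N} H.-M. Nguyen, \emph{Some new characterizations of Sobolev spaces}, J. Funct. Anal. 237 (2006).

\bibitem{RS} W. T. Read, W. Shockley, \emph{Dislocation models of crystal grain boundaries}, Phys. Rev. 78 (1950).

\bibitem{SW} K. Sch\"utte, B. L. van der Waerden, \emph{Das Problem der dreizehn Kugeln}, Math. Ann. 125 (1953).

\bibitem{T} F. Theil, \emph{A proof of crystallization in two dimensions}, Comm. Math. Phys. 262 (2006).

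\end{thebibliography}

\end{document}
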